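\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sp}{\operatorname{Sp}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{sublemm}[prop]{Sub-lemma}

\title{Polynomial entropy of projective automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the polynomial entropy of a family of translations of an abelian
surface, after blowing up fixed points. We deduce that every real number
$\alpha\geq 2$ is the polynomial entropy of an automorphism of a smooth complex
projective variety, and that the whole interval $[2,3]$ is already reached in
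dimension three.
\end{abstract}

\section{Introduction}

Marco devised polynomial entropy as a tool to compare integrable Hamiltonian
systems~\cite{Mar}. It is the exponent with which the number of distinguishable
orbit segments grows with their length, and it can be finite only when the
topological entropy is zero. Its possible values depend very much on the class
of systems, as two results illustrate. Hauseux and Le Roux realized every real
number $\alpha\geq2$ by a Brouwer homeomorphism~\cite{HLR}. By contrast, Roth,
Roth and Snoha showed that for a continuous interval map it is an integer as
soon as it is finite~\cite{RRS}.

One might expect automorphisms of compact K\"ahler manifolds to be on the rigid
side, since their topological entropy is read on cohomology and is the logarithm
of an algebraic integer~\cite{Gro,Yom}. The problem of finding the possible
values of their polynomial entropy was raised by Cantat and
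Paris-Romaskevich~\cite{CPR}. They bounded it from above by the polynomial
volume growth of the iterated graphs. This last quantity is an
integer~\cite{LOZ}, and Hu and Jiang proved that it is at most $D^2$ for a zero
entropy automorphism of a projective variety of dimension $D$~\cite{HJ}. The
polynomial entropies computed in~\cite{CPR} are integers too. That paper points
out that blowing up fixed points may change the entropy, and asks whether values
other than $0,1,2$ occur on surfaces. Here we consider the problem of values in
dimension three and higher.

In section~\ref{s.twists} we study a class of automorphisms of threefolds, which
we call blown-up twists. Their orbits can be coded by the dates at which they
pass near an exceptional divisor, and this reduces the entropy to a question on
lattice points near a complex line. In section~\ref{s.values} we choose the
lattice, and obtain the following result. We write $\Sp_D$ for the set of finite
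polynomial entropies of automorphisms of smooth complex projective varieties of
dimension $D$; by the results just quoted, $\Sp_D\subset[0,D^2]$.

\begin{theo}\label{theo}~
\begin{enumerate}
\item For every $\alpha\in[2,3]$ there is an automorphism $f_\alpha$ of a smooth
projective threefold such that $h_{pol}(f_\alpha)=\alpha$.
\item Every real number $\alpha\geq2$ belongs to some $\Sp_D$. More precisely,
there is a constant $c$ such that, for every $D\geq3$, the set $\Sp_D$ contains
all $\alpha$ with $2\leq\alpha\leq\max(D,\,D^2-cD^{3/2})$.
\item There is an isotopy class of diffeomorphisms of a closed $6$-manifold
which contains, for uncountably many $\alpha$, a diffeomorphism that has
polynomial entropy $\alpha$ and is holomorphic for some projective complex
structure.
\end{enumerate}
\end{theo}

So above $2$ there is no arithmetic restriction on the values, and $\Sp_D$ fills
$[0,D^2]$ up to a proportion that tends to $0$ as $D$ grows. We know of no
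earlier automorphism of a compact K\"ahler manifold with irrational polynomial
entropy. Point~3 rules out any formula of Gromov--Yomdin type giving $h_{pol}$
in terms of the topology of the map. The theorem says nothing about surfaces,
nor about values smaller than $2$.

The guiding idea comes from~\cite{HLR}: code an orbit by the transition times
between its rare visits to a few sets, and adjust the exponent by prescribing
which transitions exist. Hauseux and Le Roux prescribe them with staircase
gluing maps. Holomorphic maps leave no such freedom, and we store the
information in the binary digits of two periods of an abelian surface instead.
These periods are very well approximated by rational numbers at alternating
scales. This device goes back to Khintchine's singular systems~\cite{Khi}, and
was used in dynamics by Yoccoz~\cite{Yoc} and Fayad~\cite{Fay}.

\section{Polynomial entropy of blown-up twists}\label{s.twists}

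\subsection{Context and definition}

Let $f$ be a homeomorphism of a compact metric space. For $n\geq1$ put
$$\dist_n(P,P')=\max_{0\leq m<n}\dist(f^mP,f^mP'),$$
and let $S(n,\varepsilon)$, or $S_f(n,\varepsilon)$, be the largest number of
points whose mutual distances for $\dist_n$ exceed $\varepsilon$. The polynomial
entropy is the conjugacy invariant
$$
h_{pol}(f)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}
\frac{\log S(n,\varepsilon)}{\log n}.
$$

Throughout this section we fix a lattice $\Lambda\subset\bbC^2$ such that
$A=\bbC^2/\Lambda$ is projective, and integers $J>j>k\geq1$. We set
$$
e=(1,1)\in\bbC^2,\qquad \kappa=\frac jk>1,\qquad \mu=\frac{k}{J-k}.
$$
For $z=(z_1,z_2)$ we use the norm $|z|=\max(|z_1|,|z_2|)$, and we write $\|z\|$
for the distance from $z$ to $\Lambda$. Implied constants may depend on the data
fixed in this subsection.

\begin{lemm}\label{l.curve}
There are a smooth projective curve $B$, a morphism $\sigma:B\to A$, a point
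$o\in B$ and a holomorphic coordinate $w$ centered at $o$, in which $\sigma$
lifts to $\bbC^2$ as
$$\sigma(w)=w^je+O(|w|^J).$$
\end{lemm}

\begin{proof}
Every holomorphic jet at $0\in A$ is the jet of a rational function regular at
$0$. Choose such a function of the form $z_2-z_1+O(|z|^J)$. Near $0$ its zero
set is a smooth curve, with coordinate $z_1$, on which $z_2=z_1+O(|z_1|^J)$. Let
$B_1$ be the normalization of the irreducible component through $0$. Extracting
a $j$th root of a rational function on $B_1$ with a simple zero at $0$, we get a
cover $B\to B_1$ with ramification index $j$ at a point $o$ above $0$. Let
$\sigma$ be the induced map to $A$. Since $z_1\circ\sigma$ vanishes to order $j$
at $o$, it equals $w^j$ for some coordinate $w$.
\end{proof}

Consider the automorphism
$$g(z,\xi)=(z+\sigma(\xi),\xi)$$
of $Y_0=A\times B$. For $i\geq0$, let $p_i\in Y_i$ be the point above $o$ on the
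strict transform of the curve $\{0\}\times B$, and let $Y_{i+1}$ be the blow-up
of $Y_i$ at $p_i$. The functions $(u,w)=(z/w^i,w)$ form a chart of $Y_i$
centered at $p_i$, in which $g$ reads
$$(u,w)\longmapsto(u+\sigma(w)/w^i,\,w).$$
By induction, for $i<j$ the map $g$ lifts to an automorphism of $Y_i$ that fixes
$p_i$. In particular it lifts to an automorphism $f$ of the smooth projective
threefold $X=Y_k$. We call $f$ a \emph{blown-up twist}.

We fix a Riemannian metric on $X$, and identify the dense open subset $X^*$ of
$X$ lying above $B\setminus\{o\}$ with $A\times(B\setminus\{o\})$. For a point
$P=(z,w)$ of $X^*$ above a neighborhood of $o$ we have
$$f^m(P)=(z^{(m)},w),\qquad z^{(m)}=z+m\sigma(w).$$

\subsection{Distances near the exceptional divisors}

Choose $r_0\in(0,1)$ smaller than the injectivity radius of $A$. Then choose
$w_0\in(0,1)$ such that $2w_0^k<r_0$ and the coordinate $w$ is defined on a
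neighborhood of $\{|w|\leq w_0\}$. Put
$$\delta(z,w)=\max(\|z\|,|w|^k),$$
and define two subsets of $X^*$, the \emph{window} and the \emph{large window}:
$$
W=\{\|z\|\leq|w|^k,\ 0<|w|\leq w_0/2\},\qquad
W'=\{\|z\|\leq2|w|^k,\ 0<|w|\leq w_0\}.
$$

\begin{lemm}\label{l.metric}~
\begin{enumerate}
\item At a point $(z,w)$ with $0<|w|\leq w_0$, the norm in $X$ of a tangent
vector $(\dot z,\dot w)$ is
$$O\left(\frac{|\dot z|}{\delta(z,w)}+\frac{|\dot w|}{|w|}\right).$$
\item Every point of $X^*$ which is close enough to $W$ belongs to $W'$.
\end{enumerate}
\end{lemm}

\begin{proof}
On the compact set $\{\|z\|\geq r_0\}$ nothing is blown up and $\delta$ is
bounded, so the first point holds there. Assume $|z|\leq r_0$. If
$|z|\leq|w|^k$, then $\delta=|w|^k$ and we use the chart $(z/w^k,w)$. Otherwise
$|w|^i<|z|\leq|w|^{i-1}$ for some $i\in\{1,\dots,k\}$. Up to exchanging the
indices we have $\delta=|z|=|z_1|$, and we use the chart
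$$\left(\frac{z_1}{w^{i-1}},\ \frac{z_2}{z_1},\ \frac{w^i}{z_1}\right).$$
This is one of the standard charts of the $i$th blow-up. It does not contain
$p_i$, so it is a chart of $X$. In both cases the three coordinates have modulus
at most $1$. Together with $|z|\leq r_0$ and $|w|\leq w_0$, this confines the
point to a fixed compact subset of the chart, on which the metric of $X$ is
comparable to the Euclidean one. Differentiating the coordinates gives the
estimate.

For the second point, use the chart $(u,w)=(z/w^k,w)$ and note that the compact
set $\{|u|\leq1,\ |w|\leq w_0/2\}$ lies in the open set $\{|u|<2,\ |w|<w_0\}$.
\end{proof}

\subsection{Coding by the closest approach}

For $\ell>0$ and $0<d\leq1$, let $Q(\ell,d)$ be the least number of balls of
radius $d$ in $A$ needed to cover the image of the complex disk
$\{\zeta e:\zeta\in\bbC,\ |\zeta|\leq\ell\}$.

\begin{prop}\label{p.upper}
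For every $\varepsilon>0$ there is $C$ such that, for all $n\geq2$,
$$
S(n,\varepsilon)\leq C(\log n)^2\Big(n^{2+4\mu}+
\sup_{0<d\leq n^{-\mu}}t^2\min\big(t,\,Q(nd^\kappa,d)\big)\Big),
\qquad\text{where } t=1+nd^{\kappa-1}.
$$
\end{prop}

\begin{proof}
Let $\eta>0$ be small. We will cut $X^*$ into pieces of diameter $O(\eta)$ for
$\dist_n$. The constants in the estimates of distances will not depend on
$\eta$, while those in the numbers of pieces may. For $\eta$ small enough, the
closures of the pieces cover $X$ and have diameter at most $\varepsilon$, so
their number bounds $S(n,\varepsilon)$. We distinguish three invariant regions.

Above the complement of the disk $\{|w|<w_0/2\}$, the metric of $X$ is
comparable to a product metric. We cut the base into $O(n^2)$ sets of diameter
$\eta/n$ and $A$ into $O(1)$ sets of diameter $\eta$, and take their products.

Next consider the points with $0<|w|\leq w_0/2$ and $n|w|^{j-k}\leq\eta$. By
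Lemma~\ref{l.metric}, the path $\tau\mapsto(z+\tau\sigma(w),w)$,
$0\leq\tau\leq n$, has length $O(n|w|^{j-k})=O(\eta)$. Thus
$\dist_n\leq\dist+O(\eta)$ in this region, and $O(1)$ pieces are enough.

There remain the points with $(\eta/n)^{1/(j-k)}<|w|\leq w_0/2$. We code such a
point by the two numbers $r,d\in\{1,\frac12,\frac14,\dots\}$ defined by
$$
\frac r2<|w|\leq r,\qquad
\frac d2<\min\Big(1,\ \min_{0\leq m<n}\delta(z^{(m)},w)\Big)\leq d.
$$
Then $|w|^k\leq d$, so there are $O((\log n)^2)$ codes. Moreover
$\|z^{(m)}\|=O(d)$ for some $m<n$; when $d=1$ this holds because $A$ is bounded.
From now on we only consider points with a given code $(r,d)$. Note that
$r^j=O(d^\kappa)$.

Cut the range of $w$ into $O(t^2)$ cells of diameter $\eta r/t$. If $w,w'$ lie
in the same cell, then
\begin{equation}\label{e.cell}
n|\sigma(w)-\sigma(w')|=O(nr^{j-1}\cdot\eta r/t)=O(\eta\,nd^\kappa/t)=O(\eta d).
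\end{equation}
Fix a cell and a point $w_1$ in it with $|w_1|^k\leq d$. If $(z,w)$ has code
$(r,d)$ and $w$ is in the cell, then by~\eqref{e.cell} the point $z$ is at
distance $O(d)$ from the image in $A$ of the segment
$$I=\{-\tau\sigma(w_1):0\leq\tau\leq n\}.$$
This segment has length $O(nd^\kappa)=O(td)$. So the possible $z$ can be
distributed among $O(\min(t,d^{-4}))$ sets of diameter $\eta d$. If
$d\leq n^{-\mu}$, then $n|w_1|^J\leq nd^{1+1/\mu}\leq d$, hence $I$ stays at
distance $O(d)$ from the disk $\{\zeta e:|\zeta|\leq nd^\kappa\}$. In that case
$O(Q(nd^\kappa,d))$ sets are also enough.

Let $(z,w)$ and $(z',w')$ be two points of code $(r,d)$, with $w,w'$ in the same
cell and $z,z'$ in the same set. By~\eqref{e.cell}, for every $m<n$ the points
$z^{(m)}$ and $z'^{(m)}$ are at distance $O(\eta d)$ in $A$. Along the straight
segment joining $(z^{(m)},w)$ to $(z'^{(m)},w')$, the function $\delta$ varies
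by $O(\eta d)$, so it stays larger than $d/4$; likewise $|w|$ stays larger than
$r/4$. By Lemma~\ref{l.metric} this segment has length $O(\eta)$ in $X$, as
required.

A code with $d>n^{-\mu}$ therefore needs $O(t^2d^{-4})=O(n^{2+4\mu})$ pieces,
and any other code needs $O(t^2\min(t,Q(nd^\kappa,d)))$ pieces.
\end{proof}

\subsection{Coding by transition times}

To bound the entropy from below we follow~\cite{HLR}, and build orbits that visit
the window at two prescribed dates. We also record the displacement in $\bbC^2$
between the two visits, which is close to a lattice vector.

\begin{prop}\label{p.lower}
There are $\varepsilon_0,\rho_0,c_0>0$ with the following property. Let
$0<\rho\leq\rho_0$ and $L,M\geq1$. Put $n=\lfloor L(2\rho)^{-\kappa}\rfloor$ and
assume that $\rho\leq n^{-2\mu}$. Let $\cL$ be a subset of
$\{\zeta\in\bbC:L\leq|\zeta|\leq6L\}$ whose points are at mutual distances at
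least $1$, and such that for every $\zeta\in\cL$:
\begin{enumerate}
\item[(a)] $\|\zeta e\|\leq\rho$;
\item[(b)] the set $\{\tau\in[-1,2]:\|\tau\zeta e\|\leq100\rho\}$ is covered by
at most $M$ intervals of length $\rho/L$.
\end{enumerate}
Then
$$S(n,\varepsilon_0)\geq c_0\,\sharp\cL\left(\frac{L}{\rho M}\right)^2.$$
\end{prop}

\begin{proof}
Put $h=\lceil n\rho/L\rceil$. As $\kappa>1$ and $\rho$ is small, $n\rho/L$ is
large and $n/h$ is comparable to $L/\rho$. Consider the triples $(\zeta,a,b)$
where $\zeta\in\cL$, and $a\in[0,n/4]$ and $b\in[3n/4,n-1]$ are multiples of
$h$. Their number is at least a constant times $\sharp\cL\,(L/\rho)^2$. With
each of them we associate a point $P(\zeta,a,b)=(z,w)$ such that
$$w^j=\frac{\zeta}{b-a},\qquad z=-a\sigma(w).$$
We have $(2\rho)^\kappa\leq L/n\leq|w|^j\leq12L/n\leq24(2\rho)^\kappa$, hence
$$2\rho\leq|w|^k\leq48\rho.$$
Furthermore $n|w|^J=O(n\rho^{1+1/\mu})=O(\rho/n)$. So if $\rho_0$ is small
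enough, then for $0\leq m<n$,
\begin{equation}\label{e.line}
|z^{(m)}-\tau_m\zeta e|\leq\rho,\qquad\text{where }
\tau_m=\frac{m-a}{b-a}\in[-1,2].
\end{equation}

The orbit of $P(\zeta,a,b)$ is in $W$ at time $a$, because $z^{(a)}=0$. It is
also in $W$ at time $b$, because $\|z^{(b)}\|\leq2\rho$ by (a)
and~\eqref{e.line}. On the other hand, if it is in $W'$ at a time $m<n$, then
$\|\tau_m\zeta e\|\leq97\rho$. By (b) such times lie in at most $M$ intervals of
length $h$, so at most $2M$ of them are multiples of $h$.

We claim that, for $\varepsilon_0$ small enough and for a given
$P=P(\zeta,a,b)$, there are at most $4M^2$ triples $(\zeta',a',b')$ whose point
$P'=(z',w')$ satisfies $\dist_n(P,P')\leq\varepsilon_0$. By
Lemma~\ref{l.metric}, the orbit of $P$ must be in $W'$ at times $a'$ and $b'$.
This leaves at most $4M^2$ choices for $(a',b')$. Let us check that $\zeta'$ is
then determined. The projection $X\to A$ is Lipschitz, so for each $m<n$ the
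vector $z^{(m)}-z'^{(m)}$ is at distance $O(\varepsilon_0)$ from some
$\lambda_m\in\Lambda$. From $m$ to $m+1$ this vector changes by
$\sigma(w)-\sigma(w')=O(\rho^\kappa)$. For small $\varepsilon_0$ and $\rho_0$ it
follows that $\lambda_m$ does not depend on $m$. Comparing the times $a'$ and
$b'$, and applying~\eqref{e.line} to $P'$, we get
$$|\zeta'e-(b'-a')\sigma(w)|=O(\varepsilon_0)+\rho<\tfrac12.$$
At most one element $\zeta'$ of $\cL$ satisfies this inequality, and the claim
follows.

Now select a triple, discard those whose points are $\varepsilon_0$-close to its
point for $\dist_n$, and repeat. At least a proportion $1/(4M^2)$ of the triples
gets selected, and their points are $(n,\varepsilon_0)$-separated.
\end{proof}

\section{The values of polynomial entropy}\label{s.values}

We now prove Theorem~\ref{theo}. We begin by reducing it to the construction of
$f_\alpha$ for $2<\alpha<3$. This map will be a blown-up twist on a product of
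two elliptic curves and a curve $B$. The integers $j,k$ provide only countably
many choices, so the continuous parameter has to come from the lattice.

\subsection{Products}

Say that a map $F$ has \emph{exact exponent} $N$ if, for every small
$\varepsilon$, the ratio $S_F(n,\varepsilon)/n^N$ stays between two positive
constants. With the maximum metric on a product,
$$
S_f(n,\varepsilon)\,S_F(n,\varepsilon)\leq S_{f\times F}(n,\varepsilon)
\leq S_f(n,\varepsilon/2)\,S_F(n,\varepsilon/2).
$$
So in this case $h_{pol}(f\times F)=h_{pol}(f)+N$ for every $f$. The entropies
of the next two examples are computed in~\cite{CPR}. We include the argument
because we need the exponents to be exact.

\begin{lemm}\label{l.exact}
The translation $u\mapsto u+1$ of $\bbP^1$ has exact exponent $1$. If $E$ is an
elliptic curve, the automorphism
$F(x_1,\dots,x_p)=(x_1+x_2,\dots,x_{p-1}+x_p,x_p)$ of $E^p$ has exact exponent
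$p(p-1)$.
\end{lemm}

\begin{proof}
For the translation, the points $0,-1,\dots,-(n-1)$ are separated. Conversely,
an orbit segment either stays in a small disk around $\infty$, or at some time
$m<n$ it meets one of finitely many small Euclidean disks covering the
complement. The Euclidean distance is invariant and dominates the spherical one,
so the time and the small disk determine the segment up to $\varepsilon$.

For $F$, the distance $\dist_n$ is invariant under translations. It thus
suffices to see that its ball of small radius $\varepsilon$ around $0$ has
volume comparable to $n^{-p(p-1)}$. By induction on $m$, this ball is the image
of the set of $x\in\bbC^p$ such that $|F^mx|\leq\varepsilon$ for $0\leq m<n$.
The first coordinate of $F^mx$ is the polynomial $\sum_l\binom{m}{l-1}x_l$ in
$m$, and its boundedness on $\{0,\dots,n-1\}$ forces $x_l=O(n^{1-l})$.
Conversely, the inequalities $|x_l|\leq\eta n^{1-l}$ with $\eta$ small imply
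that $x$ is in the ball. The volume is therefore comparable to
$\prod_ln^{2(1-l)}=n^{-p(p-1)}$.
\end{proof}

Assume point 1 of the theorem for $2<\alpha<3$. The values $2$ and $3$ are
obtained on $(\bbP^1)^3$ by translating two or three coordinates, which
completes point 1.

For point 2, a product with the identity shows that $\Sp_D\subset\Sp_{D+1}$, and
products with translations give $[2,D]\subset\Sp_D$. Now write any $\alpha\geq2$
as $\alpha_0+N$, with $\alpha_0\in[2,3)$ and $N$ a non-negative integer. Taking
first $p\geq1$ and then $p'\geq1$ as large as possible, we can write
$$N=p(p-1)+p'(p'-1)+p'',$$
with $p\leq\sqrt N+1$, $p'\leq\sqrt{2p}+1$ and $0\leq p''<2p'$. By
Lemma~\ref{l.exact}, the value $\alpha$ is realized on the product of a
threefold and $E^p\times E^{p'}\times(\bbP^1)^{p''}$. This variety has dimension
at most $\sqrt\alpha+O(\alpha^{1/4})$, which is at most $D$ when
$\alpha\leq D^2-cD^{3/2}$ and $c$ is large enough.

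Point 3 follows from point 1 by counting. There are countably many closed smooth
$6$-manifolds up to diffeomorphism. Each has countably many isotopy classes,
since its diffeomorphism group is separable and locally path connected. So one
class contains a copy of $f_\alpha$ for uncountably many $\alpha$.

\subsection{Construction of $f_\alpha$}

Fix $\alpha\in(2,3)$. Since $2/(3-\alpha)>2$, we can choose a real number
$\beta$ such that
\begin{equation}\label{e.beta}
2<\beta<3,\qquad\beta(3-\alpha)\leq2,\qquad
\kappa:=\frac{3+\beta(3-\alpha)}{\alpha}\ \text{ is rational}.
\end{equation}
Then $\kappa>1$ and
$$\alpha=\frac{3(\beta+1)}{\beta+\kappa}.$$
Write $\kappa=j/k$, and take $J>j$ so large that $\mu=k/(J-k)$ satisfies
\begin{equation}\label{e.mu}
2+4\mu<\alpha,\qquad2\mu<\frac1{\beta+\kappa}.
\end{equation}

\paragraph{The lattice}
Put $\gamma=1-2/\beta$, so that $0<\gamma<1/\beta$, and
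$$L_\nu=2^{\nu!},\qquad q_\nu=2^{\lfloor\gamma\,\nu!\rfloor}.$$
Take $\nu_0$ so large that $8\leq q_\nu<L_\nu<q_{\nu+1}$ for all
$\nu\geq\nu_0$. We define two numbers in $(1,2)$ by
$$
\theta_1=1+\sum_{\nu\geq\nu_0,\ \nu\text{ odd}}
\Big(\frac1{q_\nu}+\frac1{L_{\nu+1}}\Big),\qquad
\theta_2=1+\sum_{\nu\geq\nu_0,\ \nu\text{ even}}
\Big(\frac1{q_\nu}+\frac1{L_{\nu+1}}\Big).
$$
Let $\theta(\nu)$ stand for $\theta_1$ when $\nu$ is odd and for $\theta_2$ when
$\nu$ is even. All denominators are distinct powers of $2$, so for
$\nu\geq\nu_0$ there is an odd integer $m_\nu$ such that
\begin{equation}\label{e.approx}
\theta(\nu)=\frac{m_\nu}{q_\nu}+\frac1{L_{\nu+1}}+O\Big(\frac1{q_{\nu+2}}\Big).
\end{equation}
With $\ii=\sqrt{-1}$, we set
$$\Lambda=(\theta_1\bbZ+\ii\theta_2\bbZ)\times(\bbZ+\ii\bbZ).$$
The torus $A=\bbC^2/\Lambda$ is a product of two elliptic curves, hence
projective. We let $f_\alpha$ be the blown-up twist associated with
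$\Lambda,j,k,J$.

\subsection{Polynomial entropy of $f_\alpha$}

All that we need to know about the lattice is contained in two estimates. The
first one holds at all scales, and the second one along a sequence of scales.

\begin{lemm}\label{l.lattice}~
\begin{enumerate}
\item As $\ell\to\infty$, we have $Q(\ell,1/s)\leq s^3\ell^{\gamma+o(1)}$,
uniformly for $1\leq s\leq\ell^{1/2}$.
\item For every large even $\nu$ there are $\rho$, $M$ and $\cL$ such that $\cL$
has all the properties required in Proposition~\ref{p.lower} with $L=L_\nu$,
and, as $\nu\to\infty$,
$$\rho=L^{-1/\beta+o(1)},\qquad M=L^{o(1)},\qquad
\sharp\cL\geq L^{1+1/\beta-o(1)}.$$
\end{enumerate}
\end{lemm}

Let us first deduce from it that $h_{pol}(f_\alpha)=\alpha$.

\paragraph{Lower bound}
With the data of point 2, the integer $n=\lfloor L(2\rho)^{-\kappa}\rfloor$
equals $L^{1+\kappa/\beta+o(1)}$. Thus $\rho=n^{-1/(\beta+\kappa)+o(1)}$, and
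by~\eqref{e.mu} we have $\rho\leq n^{-2\mu}$ for large $\nu$.
Proposition~\ref{p.lower} gives
$$S(n,\varepsilon_0)\geq L^{3(1+1/\beta)-o(1)}=n^{\alpha-o(1)}$$
along a sequence of integers $n$ tending to infinity. Hence
$h_{pol}(f_\alpha)\geq\alpha$.

\paragraph{Upper bound}
By Proposition~\ref{p.upper} and~\eqref{e.mu}, it is enough to show that
$$t^2\min(t,Q(nd^\kappa,d))\leq n^{\alpha+o(1)}$$
uniformly for $d\in(0,1]$. Put $s=1/d$ and $\ell=nd^\kappa$. Then $t=1+\ell s$
and $n=\ell s^\kappa$, so by~\eqref{e.beta}
$$n^\alpha=\ell^\alpha s^{3+\beta(3-\alpha)}.$$
If $\ell\leq s^\beta$, then
$(\ell s)^3=\ell^\alpha\ell^{3-\alpha}s^3\leq n^\alpha$, and so
$t^3\leq8n^\alpha$.

Assume now that $\ell>s^\beta$. Then $s\leq\ell^{1/2}$ and
$\ell\leq n\leq\ell^{1+\kappa/\beta}$, so point 1 of the lemma applies and gives
$$t^2Q(\ell,d)\leq\ell^{2+\gamma}s^5\,n^{o(1)}.$$
The exponent $2-\beta(3-\alpha)$ is non-negative by~\eqref{e.beta}, hence
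$s^{2-\beta(3-\alpha)}\leq\ell^{2/\beta-3+\alpha}$. As $\gamma+2/\beta=1$, we
obtain
$$\ell^{2+\gamma}s^5\leq
\ell^{2+\gamma+2/\beta-3+\alpha}\,s^{3+\beta(3-\alpha)}=n^\alpha.$$
Hence $h_{pol}(f_\alpha)\leq\alpha$.

\bigskip

Only Lemma~\ref{l.lattice} is left. We write $\langle x\rangle$ for the distance
from a real number $x$ to $\bbZ$.

\begin{proof}[Proof of the lemma, point 1]
For a real number $\theta$, let $N(\theta)$ be the least number of arcs of
length $1/s$ needed to cover the points $x\theta\in\bbR/\bbZ$, where $x\in\bbZ$
and $|x|\leq\ell+1$. Any $\zeta$ with $|\zeta|\leq\ell$ can be written
$\zeta_0+x\theta_1+\ii y\theta_2$, where $\zeta_0$ lies in a fixed bounded set
and $x,y$ are integers of modulus at most $\ell+1$. Then
$$\zeta e\equiv(\zeta_0,\ \zeta_0+x\theta_1+\ii y\theta_2)\pmod\Lambda,$$
and the second coordinate matters only modulo $\bbZ+\ii\bbZ$. Therefore
$$Q(\ell,1/s)=O\big(s^2N(\theta_1)N(\theta_2)\big).$$
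We always have $N(\theta)=O(s)$, and~\eqref{e.approx} gives, for every
$\nu\geq\nu_0$,
\begin{equation}\label{e.arcs}
N(\theta(\nu))=O\Big(q_\nu\Big(1+\frac{s\ell}{L_{\nu+1}}\Big)\Big).
\end{equation}
Let $\nu$ be defined by $L_\nu\leq\ell<L_{\nu+1}$. If $s\ell\leq L_{\nu+1}$,
then
$$N(\theta(\nu))\,N(\theta(\nu+1))=O(q_\nu s)=O(s\ell^\gamma).$$
Otherwise $\ell^{3/2}\geq L_{\nu+1}=L_\nu^{\nu+1}$, so $q_\nu=\ell^{o(1)}$.
Since $s\ell\leq L_{\nu+1}^{3/2}\leq L_{\nu+2}$, estimate~\eqref{e.arcs} at rank
$\nu+1$ gives $N(\theta(\nu+1))=O(L_{\nu+1}^\gamma)$. Thus
$$
N(\theta(\nu))\,N(\theta(\nu+1))
=O\Big(q_\nu\,\frac{s\ell}{L_{\nu+1}}\,L_{\nu+1}^\gamma\Big)
=O(q_\nu s\ell^\gamma),
$$
where the last step uses $\ell/L_{\nu+1}\leq(\ell/L_{\nu+1})^\gamma$. In both
cases $N(\theta_1)N(\theta_2)\leq s\ell^{\gamma+o(1)}$.
\end{proof}

\begin{proof}[Proof of the lemma, point 2]
Let $\nu$ be even and large, and put
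$$
L=L_\nu,\quad q=q_\nu,\quad q'=q_{\nu-1},\quad
s=q'L^{1/\beta},\quad\rho=\frac2s,\quad H=\frac{2000L}{s}.
$$
Here $q$ is comparable to $L^\gamma$, while $q'$ tends to infinity and equals
$L^{o(1)}$. Since $\gamma<1/\beta<1-1/\beta$, the ratios $s/q$, $H/q$ and $H/q'$
tend to infinity. By~\eqref{e.approx},
\begin{equation}\label{e.two}
\theta_1=\frac{m_{\nu-1}}{q'}+\frac1L+O(L^{-3}),\qquad
\theta_2=\frac{m_\nu}{q}+O(L^{-3}).
\end{equation}
Consider the set
$$\Omega=\big(q'\bbZ\cap[L,L+L/s]\big)\times\big(q\bbZ\cap[L,2L]\big),$$
whose cardinality is comparable to $L^2/(sqq')=L^{1+1/\beta-o(1)}$. Call a pair
$(x,y)\in\Omega$ \emph{bad} if there is a non-zero $(u,v)\in\bbZ\times q\bbZ$
such that
$$|u|\leq H\quad\text{and}\quad|xv-yu|\leq H.$$

\begin{sublemm}
The proportion of bad pairs in $\Omega$ tends to $0$.
\end{sublemm}

\begin{proof}
Let $(x,y)$ be bad because of $(u,v)$. Since $x,y\in[L,2L]$ and $H<L/2$, neither
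$u$ nor $v$ vanishes. Changing signs we may assume $v>0$, and then
$v/4\leq u\leq3v$. In particular $v\leq4H$.

Fix such a vector $(u,v)$. As $x$ ranges over an interval of length $L/s$, the
inequality $|xv-yu|\leq H$ confines $y$ to an interval of length $O(H)$. This
leaves $O(H/q)$ values of $y$. For each of them, $x$ is confined to an interval
of length $2H/v\geq1/2$, which leaves $O(H/v)$ values. For a given $v$ there are
at most $3v$ values of $u$, and there are at most $4H/q$ values of $v$. So the
number of bad pairs is $O(H^3/q^2)$, and their proportion is
$$
O\Big(\frac{L^3}{s^3q^2}\cdot\frac{sqq'}{L^2}\Big)
=O\Big(\frac{q'L^{2/\beta}}{s^2}\Big)=O\Big(\frac1{q'}\Big).\qedhere
$$
\end{proof}

Let $\cL$ be the set of the numbers $\zeta=x\theta_1+\ii y\theta_2$, where
$(x,y)\in\Omega$ is not bad. It has the required cardinality, its points are at
mutual distances at least $1$, and they satisfy $L\leq|\zeta|\leq6L$.

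By~\eqref{e.two} we have $\langle x\theta_1\rangle\leq1/s+O(L^{-2})$ and
$\langle y\theta_2\rangle=O(L^{-2})$. So $\zeta$ is within $\rho$ of
$\bbZ+\ii\bbZ$. As it belongs to $\theta_1\bbZ+\ii\theta_2\bbZ$, this proves
(a).

To prove (b), let $\tau\in[-1,2]$ satisfy $\|\tau\zeta e\|\leq100\rho=200/s$.
Then $\tau\zeta$ is within $200/s$ both of a number
$x'\theta_1+\ii y'\theta_2$, with $x',y'\in\bbZ$, and of a Gaussian integer.
Hence $|x'|,|y'|\leq5L$ and
\begin{equation}\label{e.visit}
|\tau x-x'|\leq\frac{200}s,\quad|\tau y-y'|\leq\frac{200}s,\quad
\langle x'\theta_1\rangle\leq\frac{400}s,\quad
\langle y'\theta_2\rangle\leq\frac{400}s.
\end{equation}
By~\eqref{e.two}, the last inequality gives
$\langle y'm_\nu/q\rangle\leq401/s<1/q$. Since $m_\nu$ is odd and $q$ is a power
of $2$, it follows that $q$ divides $y'$. The third inequality shows that $x'/L$
is within $401/s$ of a multiple of $1/q'$. So $x'$ belongs to one of $O(q')$
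fixed intervals of length $802L/s$.

Suppose that two distinct pairs $(x',y')$, coming from two values of $\tau$,
have their first coordinates in the same interval. Their difference $(u,v)$ is a
non-zero element of $\bbZ\times q\bbZ$ with $|u|\leq H$. If $\tau_0$ denotes the
difference of the two values of $\tau$, then by~\eqref{e.visit}
$$|xv-yu|=|x(v-\tau_0y)-y(u-\tau_0x)|\leq\frac{1600L}{s}\leq H.$$
This is impossible, because $(x,y)$ is not bad. So only $O(q')$ pairs $(x',y')$
occur. By the first inequality in~\eqref{e.visit}, each of them confines $\tau$
to an interval of length $200\rho/L$. Thus (b) holds with
$M=O(q')=L^{o(1)}$. This ends the proof of the lemma, and of
Theorem~\ref{theo}.
\end{proof}

\paragraph{Remark}
For these automorphisms the upper limit in the definition of $h_{pol}$ is not a
limit. Indeed, take $n=\lfloor L_{\nu+1}^{1/2}\rfloor$. For $\ell\leq n$ and
$s\leq\ell^{1/2}$, estimate~\eqref{e.arcs} gives
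$N(\theta(\nu))=O(q_\nu)=n^{o(1)}$, hence $Q(\ell,1/s)\leq s^3n^{o(1)}$. The
computation of the upper bound then goes through with $(\beta,\gamma,\alpha)$
replaced by $(2,0,\alpha')$, where $\alpha'=9/(2+\kappa)$. Here
$2<\alpha'<\alpha$, because $1<\kappa\leq5/\alpha<5/2$ and $\beta>2$. Along this
sequence of times we get, for every $\varepsilon$,
$$S(n,\varepsilon)\leq n^{\max(\alpha',\,2+4\mu)+o(1)},$$
and this exponent is smaller than $\alpha$.

\end{document}
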